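\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Exact Optimality of the $E_8$ and Leech Lattices for the
Gaussian Channel at High Signal-to-Noise Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The channel coding problem asks which point configuration of given density is decoded most reliably in Gaussian noise. Two obstacles have kept it from being solved exactly beyond the plane: the error probability is not a sum over pairs of points, and competing configurations need not be sphere packings. We solve the problem in dimensions $8$ and $24$ for every noise level below a positive threshold. The $E_8$ and Leech lattices minimize the average error probability among all constellations of the same density, and they are the only periodic minimizers. The main step is a stability inequality for sphere packing, in which both the number of defects and the elastic distortion are bounded linearly by the net compression of neighboring points. We also determine the optimal lattices at small noise in dimensions $3$ to $7$, and the densest periodic soft ball packings with small soft parameter in dimensions $8$ and $24$. Our thresholds are not explicit, and the problem at larger noise remains open.
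\end{abstract}

\noindent{\it Keywords:} channel coding problem; crystallization; infinite constellation; sphere packing; Voronoi cell.

\section{Introduction}

\subsection{Background on Coding for the Gaussian Channel}

A digital transmitter selects a point of $\R^d$, the channel adds Gaussian noise, and the receiver outputs the signal nearest to what it observes. For large signal sets, the effect of the power constraint is usually separated from the local arrangement of the signals. One then studies infinite constellations with a fixed number of points per unit volume \citep{poltyrev,izf}.

Let $X\subset\R^d$ be locally finite and let $Z\sim N(0,I_d)$. When $x\in X$ is sent at noise level $\sigma$, the error probability is
\begin{equation}\label{eq:error}
e_\sigma(x;X)=\mathbb{P}(\sigma Z\notin V_x),\qquad
V_x=\{z\colon |z|\le |z+x-y|\text{ for all }y\in X\},
\end{equation}
where $V_x$ is the Voronoi cell of $x$ translated to the origin. The goal is to minimize the average of \eqref{eq:error} over constellations of density one. The version for lattices is the channel coding problem of \citet[Chapter 3]{splag}, a companion of the packing, covering and quantizing problems.

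In the plane, the moment theorem of \citet{ft} shows that the hexagonal lattice is optimal for every $\sigma$. In higher dimensions the literature supplies bounds, chiefly as $d\to\infty$ \citep{poltyrev,izf}. The related problem of $d+1$ equal-energy signals was resolved only recently \citep{mulgund,jin}. Dimensions $8$ and $24$ are the natural next cases, since the $E_8$ and Leech lattices are the densest sphere packings \citep{viazovska,leech}. Two difficulties stand between this fact and the coding problem.

The first is the \emph{absence of a hard core}. Packing optimality gives the best exponential rate of the error as $\sigma\to0$, but it does not identify the minimizer at any fixed $\sigma$. A competitor could reduce its number of nearest neighbors by creating defects, and restore its density by a compression that depends on $\sigma$. \citet{brr} proved quantitative stability of the optimal packings. Here we need an estimate that is linear in the number of defects and that also applies to compressed configurations.

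The second is the \emph{many-body interaction}. The union bound for \eqref{eq:error} is a pair energy with a potential that is completely monotone in squared distance, so the two lattices minimize it by the theorem of \citet{universal}. However, the union bound is never attained, and minimizing it does not minimize the error. We are not aware of any $d\ge3$ and $\sigma>0$ for which an optimal infinite constellation was previously known.

\subsection{Overview of this Work}

Section~\ref{sec:model} fixes the notation and defines the defects of a constellation. Section~\ref{sec:theory} contains the results. Theorem~\ref{th:stab} is the stability inequality. Theorem~\ref{th:main} uses it to show that $E_8$ and the Leech lattice are exactly optimal on an interval $0<\sigma\le\sigma_0$, where $\sigma_0$ does not depend on the competitor. Theorems~\ref{th:lattice} and~\ref{th:soft} treat lattices in lower dimensions and soft packings. Section~\ref{sec:conclusion} discusses what remains open. Complete proofs are in the appendix.

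Our argument uses the auxiliary functions of \citet{viazovska} and \citet{leech}. Recovering an even lattice from their zeros is the uniqueness argument of \citet{ce}, which also underlies \citet{brr}. Accounting separately for defects and elastic distortion follows the crystallization proof of \citet{theil}. We combine these ideas with a local insertion argument, which charges each defect a fixed amount, and with a decomposition of the Gaussian density that isolates an exact pair interaction.

\section{The Channel Model}\label{sec:model}

\subsection{Constellations and Error Probability}

A set $X$ is \emph{periodic} if it is a finite nonempty union of cosets of a full-rank lattice $\Gamma$. Points, and ordered pairs of points, of a periodic set are always counted modulo $\Gamma$. If $X$ has $n$ points and $\Gamma$ has covolume $v$, its density is $n/v$, and we put
\[
P_\sigma(X)=\frac1n\sum_{x}e_\sigma(x;X).
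\]
For a general locally finite set, the density is $\lim_{\ell\to\infty}\ell^{-d}\#(X\cap[-\ell/2,\ell/2)^d)$, which we require to exist and be finite. In this case $P_\sigma(X)$ is the lower limit of the average error in these cubes. The two definitions agree for periodic sets.

We call $X$ \emph{$r$-separated} if distinct points are at distance at least $r$. We write $B(x,r)$ for a closed ball, $\omega$ for the volume of the unit ball, and $\bar\Phi$ for the standard normal tail.

\subsection{Contacts and Good Points}

Unless stated otherwise, $d\in\{8,24\}$ and $\Lambda$ is the $E_8$ or Leech lattice, of covolume one. Its minimum distance is $r_0=\sqrt2$ or $2$, attained by $\tau=240$ or $196560$ vectors. Let $V$ be its Voronoi cell, and set
\[
\cD=\{\sqrt{2j}\colon j\in\mathbb{Z},\ 2j\ge r_0^2\},\qquad
S=\{a\in\Lambda\colon 0<|a|\le5\}.
\]

Take tolerances $0<\eta\le\varepsilon\le1/100$, to be fixed in Theorem~\ref{th:stab}, and a periodic $(r_0-\eta)$-separated set $X$. A \emph{contact} is an ordered pair $(x,y)$ of distinct points with $|x-y|\le r_0+\eta$. Write $t_{xy}=|x-y|-r_0$ and
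\[
T=\sum_{\text{contacts}}t_{xy},\qquad Q=\sum_{\text{contacts}}t_{xy}^2 .
\]
Thus $-T$ is the net compression.

A point $x$ is \emph{good} if it is the first point of exactly $\tau$ contacts, and there are an orthogonal map $U$ and points $y_a\in X$, $a\in S$, such that
\begin{equation}\label{eq:good}
\max_{a\in S}|y_a-x-Ua|\le\varepsilon,\qquad
X\cap B(x,4)\subset\{x\}\cup\{y_a\colon a\in S\}.
\end{equation}
For a good point, we choose $U$ and $(y_a)$ to minimize the maximum in \eqref{eq:good}, and call its value $\delta(x)$. The contacts of $x$ are then exactly the pairs $(x,y_a)$ with $|a|=r_0$. All other points are \emph{bad}, and $b$ denotes their number.

\section{Theoretical Results}\label{sec:theory}

\subsection{Optimality in Dimensions 8 and 24}

We rely on the following published facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} There is a radial Schwartz function $g$ with $g(0)=\hat g(0)=1$ and $\hat g\ge0$, such that for $r>r_0$,
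\[
g(r)=\sin^2(\pi r^2/2)\int_0^\infty A(t)e^{-\pi r^2t}\,dt ,
\]
where $A\le0$ is continuous and not identically zero. Moreover $g(r_0)=0$ \citep{viazovska,leech}.
\item\label{F2} Up to isometry, $\Lambda$ is the only even unimodular lattice in $\R^d$ with minimum distance at least $r_0$. Its covering radius is at most $\sqrt2$ \citep{splag}.
\item\label{F3} The facets of $V$ correspond to the minimal vectors and, when $d=24$, the vectors of squared length $6$. The automorphism group of $\Lambda$ is transitive on each of these shells \citep{splag}.
\end{enumerate}

By \ref{F1}, $g\le0$ on $[r_0,\infty)$, its zeros there are the elements of $\cD$, and those beyond $r_0$ are exactly double. Appendix~\ref{sec:lp} shows that $\beta=-g'(r_0)>0$. Fix $C_0\ge1$ such that
\begin{equation}\label{eq:gtaylor}
g(r_0+t)\le\beta(-t+C_0t^2)\qquad(|t|\le1).
\end{equation}

We first describe how a Voronoi cell responds to a small displacement of the neighboring points.

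\begin{lemma}\label{lm:cell}
Let $\Lambda$ be any lattice with Voronoi cell $V$, and let $S\subset\Lambda\setminus\{0\}$ be a finite set containing all vectors that define facets. For $y=(y_a)_{a\in S}$ put
\[
K(y)=\{z\colon\ip{z}{y_a}\le|y_a|^2/2\text{ for all }a\in S\},\qquad
\delta=\max_a|y_a-a|.
\]
There is $\varepsilon_0>0$ such that, if $\delta\le\varepsilon_0$, then $K(y)\subset1.1V$ and every bounded radial Lipschitz function $w$ satisfies
\[
\int_{K(y)}w-\int_Vw=\sum_{a\in S}A_a(w)\,(|y_a|-|a|)+O(\|w\|\delta^2).
\]
Here $\|w\|=\sup|w|+\mathrm{Lip}(w)$, and $A_a(w)=\frac12\int_{F_a}w\,d\mathcal H^{d-1}$ with $F_a=\{u\in V\colon\ip ua=|a|^2/2\}$. The implied constant depends only on $\Lambda$ and $S$.
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:pf-cell}.
\end{proof}

For a periodic $(r_0-\eta)$-separated set with $n$ points and period volume $v$, define
\[
D=-T+C_0Q+\frac{v-n}{\beta},\qquad
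G=-\sum_{(x,y)\colon|x-y|>r_0+\eta}g(|x-y|).
\]

\begin{theorem}\label{th:stab}
There are constants $\varepsilon,\eta,C>0$, depending only on $d$, with $\eta\le\varepsilon\le\min\{\varepsilon_0,1/100\}$ and $\eta\le1/(8C_0)$, such that every periodic $(r_0-\eta)$-separated set satisfies
\[
0\le G\le\beta D,\qquad b+\sum_{x\ \mathrm{good}}\delta(x)^2\le C(D+Q).
\]
\end{theorem}
\begin{proof}[Proof sketch]
Poisson summation gives $G\le\beta D$, which pays for all short distances that are far from $\cD$. Around any remaining point, the set is close to a subset of an even lattice. Either this subset is a complete piece of $\Lambda$, or a local change makes room for one more point. We perform many such changes at once and apply Poisson summation to the enlarged set. This bounds the number of changes by $2\beta D$. The double zeros of $g$ then control the distortion at the other points. The full argument is in Appendix~\ref{sec:pf-stab}.
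\end{proof}

Next we separate the pair interaction from the rest of the error. Let $\varphi_\sigma$ be the density of $\sigma Z$, regarded also as a function of the radius. With $\rho=0.55r_0$, put
\[
w_1=(\varphi_\sigma-\varphi_\sigma(\rho))_+,\qquad w_2=\varphi_\sigma-w_1,\qquad
\psi(r)=\int_{z_1>r/2}w_1(z)\,dz,
\]
and let $p=\psi(r_0)$, $\lambda=-\psi'(r_0)$ and $\zeta=\|w_2\|+\int w_2$.

\begin{lemma}\label{lm:split}
Fix any $d\ge2$, $r_0>0$ and $0<\eta\le r_0/50$.
\begin{enumerate}[label=(\roman*)]
\item If $X$ is $(r_0-\eta)$-separated, then
$e_\sigma(x;X)=\sum_{y\ne x}\psi(|y-x|)+\int_{\R^d\setminus V_x}w_2$.
\item For small $\sigma$ and all $|t|\le\eta$, we have $\psi(r_0+t)\ge p-\lambda t+\lambda t^2/(4\eta)$.
\item As $\sigma\to0$, we have $p/\lambda\to0$, $\zeta/\lambda\to0$ and $\bar\Phi\big((r_0-\eta)/(2\sigma)\big)/\lambda\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
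See Appendix~\ref{sec:pf-split}.
\end{proof}

Compression therefore costs $\lambda$ per unit, while a missing contact or a distorted cell can save only $o(\lambda)$. Theorem~\ref{th:stab} turns this comparison into our main result.

\begin{theorem}\label{th:main}
Let $d\in\{8,24\}$. There is $\sigma_0>0$ such that, for every $0<\sigma\le\sigma_0$ and every constellation $X\subset\R^d$ of density at least one,
\[
P_\sigma(X)\ge P_\sigma(\Lambda).
\]
If $X$ is periodic, equality holds only when $X$ is congruent to $\Lambda$.
\end{theorem}
\begin{proof}
See Appendix~\ref{sec:pf-main}.
\end{proof}

Uniqueness cannot extend to all constellations, because changing finitely many points does not affect $P_\sigma$.

\subsection{Lattices in Lower Dimensions and Soft Packings}

When only lattices compete, there are no defects and the two lemmas suffice.

\begin{theorem}\label{th:lattice}
For $d=3,4,5,6,7$ and all sufficiently small $\sigma$, the unique lattice of covolume one that minimizes $P_\sigma$ is, up to isometry and scaling, $A_3,D_4,D_5,E_6,E_7$, respectively.
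\end{theorem}
\begin{proof}
See Appendix~\ref{sec:pf-lattice}.
\end{proof}

\citet{bl} asked how much of space can be covered when all balls of a packing are enlarged by a factor $1+\alpha$. Theorem~\ref{th:stab} answers this for small $\alpha$ in our two dimensions.

\begin{theorem}\label{th:soft}
Let $d\in\{8,24\}$ and let $\alpha>0$ be sufficiently small. Among periodic $r_0$-separated sets, $\Lambda$ maximizes the fraction of space covered by the balls of radius $(1+\alpha)r_0/2$ about the points.
\end{theorem}
\begin{proof}
See Appendix~\ref{sec:pf-soft}.
\end{proof}

\section{Conclusion and Future Directions}\label{sec:conclusion}

We have shown that, at sufficiently high signal-to-noise ratio, no constellation in dimension $8$ or $24$ is more reliable than the densest lattice. The conclusion is exact at each such noise level.

Three questions are left open. First, our proof uses compactness and gives no numerical value for $\sigma_0$. Second, it says nothing about large noise. That case is closely tied to the unresolved optimality of these lattices as quantizers. Third, extending Theorem~\ref{th:lattice} to arbitrary constellations would require a substitute for $g$ in dimensions $3$ to $7$.

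\clearpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}{\large\bf APPENDIX}\end{center}

\section{The Linear Programming Bound}\label{sec:lp}

We recall the inequality of \citet{ce}. If $X$ has $m$ points and period lattice $\Gamma$ of covolume $v$, Poisson summation gives
\[
\sum_{x\in X/\Gamma}\ \sum_{y\in X}g(|x-y|)
=\frac1v\sum_{\xi\in\Gamma^*}\hat g(\xi)\Big|\sum_{x\in X/\Gamma}e^{2\pi i\ip\xi x}\Big|^2\ge\frac{m^2}{v}.
\]
Removing the diagonal and using $(m-v)^2\ge0$, we obtain
\begin{equation}\label{eq:lp}
\sum_{(x,y)\colon x\ne y}g(|x-y|)\ge m-v .
\end{equation}

Since $\Lambda$ is self-dual, $\sum_{a\in\Lambda}g(ca)=c^{-d}\sum_{a\in\Lambda}\hat g(a/c)$ for $c>0$. At $c=1$ this forces $\hat g$ to vanish on $\Lambda\setminus\{0\}$. Its gradient vanishes there too, because $\hat g\ge0$. Differentiating at $c=1$ gives $\tau r_0g'(r_0)=-d$, so $\beta>0$.

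\section{Proofs for Section~\ref{sec:theory}}

Constants in this section never depend on $X$ or $\sigma$.

\subsection{Proof of Lemma~\ref{lm:cell}}\label{sec:pf-cell}

The gauge $\|z\|_V=\max_{a\in S}2\ip za/|a|^2$ is comparable to $|z|$. For $z\in K(y)$ it is at most $1+O(\delta)(1+|z|)$. Hence $K(y)\subset1.1V$ for small $\delta$, and we may work in a fixed ball containing $2V$.

Let $\xi_a=y_a-a$ and $H_a=\{z\colon\ip za=|a|^2/2\}$. We have
\[
\ip z{y_a}-|y_a|^2/2=\ip za-|a|^2/2+\ip{\xi_a}{z-a}-|\xi_a|^2/2 .
\]
So, for some $C_1$, the $a$th constraints of $V$ and $K(y)$ can disagree only within distance $C_1\delta$ of $H_a$. The hyperplanes $H_a$ are distinct. Thus the points of our ball within $3C_1\delta$ of two of them have volume $O(\delta^2)$, and may be ignored.

Every remaining point at which the two sets differ has the form $u+ta/|a|$, with $u\in H_a$ and $|t|\le C_1\delta$, for a single $a$. At such a point, the other constraints of either set hold exactly when $u\in F_a$. The $a$th constraint of $V$ reads $t\le0$, and that of $K(y)$ reads
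\[
t\le\ip{\xi_a}{a-u}/|a|+O(\delta^2).
\]
Integrating in $t$ and using the Lipschitz bound gives
\[
\int_{K(y)}w-\int_Vw=\sum_a\int_{F_a}w(u)\frac{\ip{\xi_a}{a-u}}{|a|}\,d\mathcal H^{d-1}(u)+O(\|w\|\delta^2).
\]
The map $u\mapsto a-u$ preserves both $F_a$ and $|u|$ on $F_a$. We may therefore replace $a-u$ by $a/2$ in the integral. Finally, $\ip{\xi_a}a/|a|=|y_a|-|a|+O(\delta^2)$. \qed

\subsection{Proof of Theorem~\ref{th:stab}}\label{sec:pf-stab}

Choose $s\ge10$ so large that
\begin{equation}\label{eq:s}
(s-5)^d>(s+74)^d/\sqrt2,
\end{equation}
and put $R=s+2$. We will choose $\varepsilon$ small in terms of $R$, and then $\eta$ small in terms of $\varepsilon$. All our sets are $1$-separated, so a ball of fixed radius contains boundedly many points.

Passing to a sublattice of $\Gamma$ multiplies both sides of the claimed inequalities by its index. We may thus assume that all nonzero vectors of $\Gamma$ are longer than $2R+2$.

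By \eqref{eq:gtaylor} and \eqref{eq:lp},
\begin{equation}\label{eq:G}
0\le G\le\sum_{\text{contacts}}g(|x-y|)+v-n\le\beta D .
\end{equation}
This proves the first assertion.

\subsubsection{Regular Points}

Call $x$ \emph{regular} if every distance between distinct points of $X\cap B(x,R)$ is within $\eta$ of $\cD$. Near an irregular point there is a pair whose distance lies in the compact set
\[
\{r\in[r_0+\eta,2R]\colon\operatorname{dist}(r,\cD)\ge\eta\}.
\]
The function $-g$ has a positive minimum on this set. Each pair is used by boundedly many points, so
\begin{equation}\label{eq:irr}
\#\{\text{irregular points}\}\le CG .
\end{equation}

Given $\varepsilon$, the following holds when $\eta$ is small enough. For every regular $x$, the set $Y=(X-x)\cap B(0,R)$ admits a map $y\mapsto y^*$ with
\[
0^*=0,\qquad |y-y^*|\le\varepsilon,\qquad |y^*-z^*|\in\cD\quad(y\ne z).
\]
Indeed, a sequence of counterexamples with $\eta\to0$ would have a subsequence of constant cardinality that converges point by point. Its limit would supply the required map. We fix such an $\eta\le\min\{\varepsilon,1/(8C_0)\}$.

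Let $Y^*$ be the image of $Y$. Its vectors have even squared lengths and, by polarization, integer inner products. They therefore generate an even lattice $L$, possibly of rank less than $d$.

\subsubsection{Local Structure at a Regular Point}

We distinguish three cases.

\emph{Case 1: some $z\in B(0,s)$ is at distance at least $r_0$ from $Y^*$.} Then $x+z$ is at distance at least $r_0-\varepsilon$ from all of $X$. We can insert this point.

Outside Case 1, for every unit vector $u$ there is a point of $Y^*$ at distance less than $r_0$ from $2r_0u$. This point has length at most $3r_0$ and is not orthogonal to $u$. Choosing $u$ successively, we find $d$ independent vectors in $L$ of length at most $3r_0$. Thus $L$ has full rank and covering radius at most $3dr_0/2\le72$.

\emph{Case 2: Case 1 fails and $L$ is not isometric to $\Lambda$.} The squared covolume of $L$ is a positive integer. If it is at least $2$, then comparing volumes of Voronoi cells gives
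\begin{equation}\label{eq:sparse}
\#(Y^*\cap B(0,s))\le\omega(s+74)^d/\sqrt2 .
\end{equation}
If it is $1$, then \ref{F2} shows that $d=24$ and that $L$ contains a vector $h$ of length $\sqrt2$. The subsets $Y^*$ and $Y^*+h$ of $L$ are disjoint, so \eqref{eq:sparse} holds again.

Now remove all points $x+y$ with $|y^*|\le s$, and insert $x+(\Lambda\cap B(0,s-3))$. By \ref{F2}, we insert at least $\omega(s-5)^d$ points. By \eqref{eq:s}, the number of points increases. Each inserted point is at distance at least $r_0$ from every other point of the new set.

\emph{Case 3: Case 1 fails and $L=U\Lambda$ with $U$ orthogonal.} A point of $L\cap B(0,s)$ missing from $Y^*$ would put us in Case 1. Hence \eqref{eq:good} holds, where $y_a$ is determined by $(y_a-x)^*=Ua$. Put $y_0=x$.

Distinct elements of $\cD\cap[0,11]$ differ by more than $2\varepsilon+\eta$. Regularity therefore gives
\begin{equation}\label{eq:close}
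\big||y_a-y_{a'}|-|a-a'|\big|\le\eta\qquad(a,a'\in S\cup\{0\}).
\end{equation}
In particular $x$ has exactly $\tau$ contacts, and so it is good.

\subsubsection{Counting the Defects}

Among the points in Cases 1 and 2, select a maximal family with mutual distances greater than $2R+2$ on $\R^d/\Gamma$. Let $J$ be its size. By maximality, these two cases contain at most $CJ$ points.

Perform all the selected changes periodically. They do not interfere with one another, and the resulting set $X^+$ has at least $n+J$ points.

We bound its pair sum from above. Surviving pairs that were not contacts contribute nonpositive terms. Each change removes boundedly many contacts, and $|g|=O(\eta)$ on these. A pair involving a new point contributes a positive term only in Case 1. There are boundedly many such pairs per change, each contributing $O(\varepsilon)$. Consequently,
\[
\sum_{\substack{(x,y)\text{ in }X^+\\x\ne y}}g(|x-y|)
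\le\sum_{\text{contacts of }X}g(|x-y|)+C_R\,\varepsilon J,
\]
where $C_R$ does not depend on $\varepsilon$ or $\eta$.

We choose $\varepsilon\le\min\{\varepsilon_0,1/100,1/(2C_R)\}$. By \eqref{eq:lp}, the left side is at least $n+J-v$. Hence \eqref{eq:G} gives $J\le2\beta D$. Together with \eqref{eq:irr}, this shows that all but $CD$ points are regular and in Case 3. In particular $b\le CD$. The good points not in Case 3 contribute at most $CD$ to $\sum\delta(x)^2$.

\subsubsection{Bounding the Distortion}

For $x$ in Case 3, let
\[
\Delta(x)^2=\sum_{a,a'\in S\cup\{0\}}\big(|y_a-y_{a'}|-|a-a'|\big)^2 .
\]
Polarization gives $\ip{y_a-x}{y_{a'}-x}=\ip a{a'}+O(\Delta(x))$. Fix a basis $a_1,\dots,a_d\in S$ of $\R^d$, and define $M$ by $Ma_i=y_{a_i}-x$. Then
\[
M^\top M=I+O(\Delta(x)),\qquad M^\top(y_a-x)=a+O(\Delta(x)).
\]
By the polar decomposition, $M$ is within $O(\Delta(x))$ of an orthogonal map. It follows that $\delta(x)=O(\Delta(x))$.

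Consider a term of $\Delta(x)^2$ with $a\ne a'$, and recall \eqref{eq:close}. If $|a-a'|=r_0$, it is a term of $Q$. Otherwise it is at most $-Cg(|y_a-y_{a'}|)$, because the zero of $g$ at $|a-a'|$ is exactly double and only finitely many zeros occur. Each pair is used boundedly often. Thus $\sum_x\Delta(x)^2\le C(Q+G)$, and \eqref{eq:G} finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lm:split}}\label{sec:pf-split}

(i) Suppose that $|z|\le\rho$ and that $x+z$ is closer to two other points $y,y'$ than to $x$. Then $x,y,y'$ lie in a ball of radius $\rho$, so their three squared distances sum to at most $9\rho^2$. This contradicts $3(r_0-\eta)^2>9\rho^2$. Hence the half-spaces whose union is $\R^d\setminus V_x$ are disjoint on the support of $w_1$, which gives the formula.

(ii) Put $k(r)=-\psi'(r)=\frac12\int_{z_1=r/2}w_1\,d\mathcal H^{d-1}$ and $\mu=r_0/(8\sigma^2)$. The function $e^{|z|^2/(2\sigma^2)}w_1(z)$ is nonincreasing in $|z|$. Hence $e^{r^2/(8\sigma^2)}k(r)$ is nonincreasing for $r\ge0$, and
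\begin{equation}\label{eq:k}
k(r_0+u)\le\lambda e^{-\mu u}\quad(u\ge0),\qquad
k(r_0-u)\ge\lambda e^{\mu u}\quad(0\le u\le r_0).
\end{equation}
For either sign of $t$, integration gives
\[
\psi(r_0+t)-p+\lambda t\ge\lambda\int_0^{|t|}(1-e^{-\mu u})\,du .
\]
Once $\mu\eta\ge1$, concavity gives $1-e^{-\mu u}\ge u/(2\eta)$ on $[0,\eta]$. This proves (ii).

(iii) By \eqref{eq:k}, $p\le\lambda/\mu$. Since $\rho>r_0/2$, direct integration gives
\[
\lambda\sim\frac{e^{-r_0^2/(8\sigma^2)}}{2\sqrt{2\pi}\,\sigma},\qquad
\zeta=O\big(\sigma^{-d-2}e^{-\rho^2/(2\sigma^2)}\big).
\]
The three limits follow. \qed

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:pf-main}

Fix $\varepsilon$ and $\eta$ as in Theorem~\ref{th:stab}. We have $\psi(r)=0$ for $r\ge1.1r_0$, and every nonminimal nonzero vector of $\Lambda$ is longer than this. Lemma~\ref{lm:split} therefore gives
\begin{equation}\label{eq:PL}
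P_\sigma(\Lambda)=\tau p+\int_{\R^d\setminus V}w_2=o(\lambda).
\end{equation}

\subsubsection{Periodic Constellations}

Dilating a periodic set by a factor greater than one strictly lowers its error. So it suffices to treat density exactly one, in which case $X$ has $v$ points.

Delete every point that has another point at distance less than $r_0-\eta$. Each deleted point had error at least
\[
E=\bar\Phi\big((r_0-\eta)/(2\sigma)\big).
\]
If no point remains, then $P_\sigma(X)\ge E>P_\sigma(\Lambda)$ for small $\sigma$. Otherwise, let $X'$ be the remaining set and $n\le v$ its number of points. It is $(r_0-\eta)$-separated. From now on, $V_x,T,Q,D,G,b$ refer to $X'$.

Deleting points enlarges the other cells. By Lemma~\ref{lm:split}(i) and \eqref{eq:PL},
\begin{equation}\label{eq:master}
v\{P_\sigma(X)-P_\sigma(\Lambda)\}\ge(v-n)\{E-P_\sigma(\Lambda)\}+I_1-I_2,
\end{equation}
where
\[
I_1=\sum_{\text{contacts}}\psi(r_0+t_{xy})-\tau pn,\qquad
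I_2=\sum_{x\in X'}\Big(\int_{V_x}w_2-\int_Vw_2\Big).
\]

There are at least $\tau(n-b)$ contacts. Lemma~\ref{lm:split}(ii) and $1/(4\eta)\ge2C_0$ give
\begin{equation}\label{eq:I1}
I_1\ge\lambda(-T+2C_0Q)-\tau pb\ge\lambda(D+Q)-\frac\lambda\beta(v-n)-\tau pb .
\end{equation}

We turn to $I_2$. A bad point contributes at most $\zeta$. For a good point, apply Lemma~\ref{lm:cell} to the vectors $U^\top(y_a-x)$. The resulting polytope lies in $1.1V\subset B(0,2)$. By \eqref{eq:good}, no other point of $X'$ can cut it, so it equals $U^\top V_x$.

Let $s_1(x)$ and $s_2(x)$ be the sums of $|y_a-x|-|a|$ over the two shells in \ref{F3}, with $s_2=0$ when $d=8$. By transitivity, $A_a(w)$ has a common value $A_j(w)$ on shell $j$. It vanishes off these shells. Thus
\begin{align*}
\int_{V_x}w_2-\int_Vw_2&=A_1(w_2)s_1(x)+A_2(w_2)s_2(x)+O(\zeta\delta(x)^2),\\
\operatorname{vol}(V_x)-1&=A_1(1)s_1(x)+A_2(1)s_2(x)+O(\delta(x)^2).
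\end{align*}
Put $\theta=A_2(w_2)/A_2(1)$ when $d=24$, and $\theta=0$ when $d=8$. Then $0\le\theta\le\zeta$. Subtracting $\theta$ times the second line from the first eliminates $s_2$:
\[
\int_{V_x}w_2-\int_Vw_2=\theta\{\operatorname{vol}(V_x)-1\}+\theta's_1(x)+O(\zeta\delta(x)^2),
\]
where $\theta'=A_1(w_2)-\theta A_1(1)=O(\zeta)$ does not depend on $x$.

The Voronoi cells tile space, and each point has boundedly many contacts. Therefore
\[
\sum_{x\text{ good}}\{\operatorname{vol}(V_x)-1\}\le v-n+b,\qquad
\sum_{x\text{ good}}s_1(x)=T+O(b).
\]
The definition of $D$ gives $|T|\le C(D+Q+v-n)$. Using Theorem~\ref{th:stab}, we conclude that
\begin{equation}\label{eq:I2}
I_2\le C\zeta(D+Q+v-n).
\end{equation}

Insert \eqref{eq:I1}, \eqref{eq:I2} and $b\le C(D+Q)$ into \eqref{eq:master}. By Lemma~\ref{lm:split}(iii) and \eqref{eq:PL}, there is $\sigma_0$, depending only on $d$, such that
\[
v\{P_\sigma(X)-P_\sigma(\Lambda)\}\ge\frac\lambda2\,(D+Q+v-n)\ge0\qquad(\sigma\le\sigma_0).
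\]

In the case of equality, $X'=X$ and $Q=D=G=0$. All nonzero distances in $X$ then belong to $\cD$. After a translation, $X$ contains $0$ and generates an even lattice $L\supset\Gamma$. This lattice has density at most one and contains the $\Gamma$-periodic set $X$ of density one. Hence $X=L$, and $L$ is unimodular. By \ref{F2}, it is isometric to $\Lambda$.

\subsubsection{General Constellations}

Let $X_\ell$ be the $\ell\mathbb{Z}^d$-periodic extension of $X\cap[-\ell/2,\ell/2)^d$. Fix $h>0$. If $x\in X$ lies in this cube at distance more than $h$ from its boundary, then $X$ and $X_\ell$ agree on $B(x,h)$. Hence
\[
e_\sigma(x;X_\ell)\le e_\sigma(x;X)+\mathbb{P}(\sigma|Z|\ge h/2).
\]
Because $X$ has a finite positive density, the proportion of other points tends to zero. Letting $\ell\to\infty$ and then $h\to\infty$ gives $\liminf_\ell P_\sigma(X_\ell)\le P_\sigma(X)$.

The densities of $X_\ell$ converge to that of $X$. We can thus choose $c_\ell\le1$ with $c_\ell\to1$ such that $c_\ell X_\ell$ has density at least one. The periodic case gives
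\[
P_\sigma(X_\ell)=P_{c_\ell\sigma}(c_\ell X_\ell)\ge P_{c_\ell\sigma}(\Lambda)\longrightarrow P_\sigma(\Lambda).
\]
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:lattice}}\label{sec:pf-lattice}

In this proof $\Lambda$ is the stated root lattice scaled to covolume one, and $S$ is its set of $\tau$ minimal vectors, of length $r_0$. We use the following classical facts \citep{splag}:
\begin{itemize}
\item $\Lambda$ is the unique densest lattice in its dimension.
\item $S$ defines the Voronoi cell and is a single orbit of the automorphism group. All other nonzero vectors have length at least $\sqrt2r_0$.
\item $\sum_{a\in S}aa^\top$ is a multiple of $I$, and the matrices $aa^\top$ span the symmetric matrices.
\end{itemize}

Suppose that, along a sequence $\sigma\to0$, there are lattices $L$ of covolume one, not isometric to $\Lambda$, with $P_\sigma(L)\le P_\sigma(\Lambda)$. If $r(L)$ is the minimum distance of $L$, then
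\[
\bar\Phi\big(r(L)/(2\sigma)\big)\le\tau\bar\Phi\big(r_0/(2\sigma)\big),
\]
so $\liminf r(L)\ge r_0$. By Mahler's compactness theorem and uniqueness, we may pass to a subsequence and rotate so that $L=M\Lambda$. Here $M$ is positive definite, $\det M=1$, and $0<\delta=\|M-I\|\to0$.

Put $t_a=|Ma|-r_0=\ip a{(M-I)a}/r_0+O(\delta^2)$. Since $\operatorname{tr}(M-I)=O(\delta^2)$, the third fact gives
\[
T=\sum_at_a=O(\delta^2),\qquad Q=\sum_at_a^2\ge c\delta^2
\]
for some $c>0$. Fix $\eta\le r_0/50$ so small that $-T+Q/(4\eta)\ge\delta^2$ eventually.

The Voronoi cell of $L$ is contained in $K((Ma)_{a\in S})$. Lemma~\ref{lm:cell} shows that the integral of $w_2$ over this polytope is $\int_Vw_2+O(\zeta\delta^2)$. By Lemma~\ref{lm:split},
\[
P_\sigma(L)-P_\sigma(\Lambda)\ge\lambda\delta^2-O(\zeta\delta^2)>0
\]
eventually, a contradiction. \qed

\subsection{Proof of Theorem~\ref{th:soft}}\label{sec:pf-soft}

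For an $r_0$-separated set, every $t_{xy}$ lies in $[0,\eta]$. Hence $C_0Q\le T/8$, and
\[
0\le D\le-\tfrac78T+(v-n)/\beta .
\]
Theorem~\ref{th:stab} then gives $n\le v$ and $T+b\le C(v-n)$.

Let $r=(1+\alpha)r_0/2$ with $\alpha r_0\le\eta$, and let $\chi(u)$ be the volume of $\{|z|\le r,\ z_1>u/2\}$. Only contacts cut caps from the ball of radius $r$ about a point. These caps are disjoint, by the proof of Lemma~\ref{lm:split}(i). So the covered volume per period is
\[
n\omega r^d-\sum_{\text{contacts}}\chi(r_0+t_{xy}).
\]
For $\Lambda$, the covered fraction is $f=\omega r^d-\tau\chi(r_0)\ge\omega(r_0/2)^d$.

As $\alpha\to0$, both $\chi(r_0)$ and the Lipschitz constant of $\chi$ on $[r_0,\infty)$ tend to zero. There are at least $\tau(n-b)$ contacts, so the covered volume is at most
\[
nf+o(1)(b+T)\le nf+o(1)(v-n),
\]
uniformly in the set. For small $\alpha$ this is at most $vf$. \qed

\end{document}
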